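\documentclass[11pt, oneside]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Estimated transversality without large powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Donaldson's estimated transversality theorem concerns high powers of a positive line bundle over a fixed manifold. We show that in the holomorphic setting neither the high power nor the fixed manifold is needed. Every projective variety of dimension $n$ carries $n+1$ linear forms whose squared norms add up to a function between $\eta$ and $1$, where $\eta>0$ depends only on $n$ and on a bound for one integral over the variety. For a balanced variety this integral is the degree divided by the number of homogeneous coordinates. Nothing is assumed about curvature or singularities. The same holds for sections of any globally generated bundle whose rank exceeds the dimension. We deduce that uniformly transverse hypersurfaces and pencils exist as soon as $L^2$ sections generate jets uniformly, for instance in the canonical system of hyperbolic surfaces of unbounded genus.
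\end{abstract}

\section{Introduction}

Estimated transversality was introduced by Donaldson in \cite{do1} and \cite{do2} in order to construct symplectic submanifolds and Lefschetz pencils. It is an asymptotic notion. A manifold and a positive line bundle $L$ are fixed, and one asks for sections of $L^k$ that are transverse to zero by a margin which does not deteriorate as $k$ grows. Sena-Dias \cite{se} pointed out that this says something surprising even about polynomials. On a K\"ahler manifold of complex dimension $n$ it gives, for large $k$, holomorphic sections with
\begin{equation}\label{shell}
\eta\leq |s_0|^2+\cdots+|s_n|^2\leq 1,
\end{equation}
and on $S^2$ it gives pairs of binary forms of arbitrarily high degree sending $S^3$ into a fixed spherical shell. She took up Donaldson's question of how large $\eta$ can be, and looked for other explanations of why such sections exist. The purpose of this paper is to find out what $\eta$ depends on. It turns out that the power $k$, the curvature and even the smoothness of the manifold play no role.

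Varieties will be reduced and of pure dimension, but may be singular or reducible. Let $X\subset\CP^N$ be a variety of dimension $n$, and let $\omega$ be the Fubini-Study form for which a line has area $1$. Representing points by unit vectors, set
\begin{equation}\label{beta1}
\beta(X)=\max_{y\in X}\int_X|\langle x,y\rangle|^2\,\omega^n(x).
\end{equation}
This measures how much of the volume of $X$ is far from being orthogonal to one of its points. Our main result is the following:

\begin{theorem}\label{main}
For every $n$ and $\beta$ there is $\eta>0$ with the following property. If $X\subset\CP^N$ is a variety of dimension $n$ with $\beta(X)\leq\beta$, then there are linear forms $s_0,\dots,s_n$ on $\C^{N+1}$ which satisfy (\ref{shell}) at every unit vector representing a point of $X$.
\end{theorem}

The constant does not depend on $N$ or on the degree of $X$. The number of forms cannot be reduced, because $n$ forms always have a common zero. For the Kodaira embeddings of a fixed polarized K\"ahler manifold, the asymptotics of the Bergman kernel \cite{ze} show that $\beta$ tends to $n!$, so the statement quoted above is a special case. There are many other cases. Recall that $X$ is {\em balanced} if $\int_X xx^*\,\omega^n$ is a multiple of the identity.

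\begin{cor}\label{balanced}
Let $X\subset \CP^N$ be a variety of dimension $n$ and degree $d$.
\begin{enumerate}
\item If $X$ is balanced, then (\ref{shell}) can be achieved by linear forms, with $\eta$ depending only on $n$ and on an upper bound for $d/(N+1)$. In particular, one absolute constant serves for the balanced embeddings of all smooth curves, of all genera $g\geq1$, by complete linear systems of degree greater than $2g$.
\item For any $X$ and every $k\geq1$ there are homogeneous polynomials $p_0,\dots,p_n$ of degree $k$ such that
\[
\eta|z|^{2k}\leq|p_0(z)|^2+\cdots+|p_n(z)|^2\leq|z|^{2k}
\]
on the cone over $X$, with $\eta$ depending only on $n$ and $d$.
\end{enumerate}
\end{cor}

Theorem \ref{main} is a case of a statement about vector bundles. Let $V$ be a finite dimensional Hermitian vector space and $G$ the Grassmannian of $R$-planes in $V$. Write $\omega$ for the pullback of the Fubini-Study form by the Pl\"ucker embedding, and $P_x$ for the orthogonal projection onto the plane $x$. An element $s\in V^*$ is a section of the dual tautological bundle, and $|s|(x)$ is the norm of its restriction to $x$. For a variety $X\subset G$ of dimension $n$ we extend (\ref{beta1}) by setting
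\[
K(x,y)=\tr(P_xP_y),\qquad \beta(X)=\max_{y\in X}\int_XK(x,y)\,\omega^n(x).
\]

\begin{theorem}\label{bundle}
Given $0\leq n<R$, $\beta>0$ and $0<\delta\leq1$, there is $\eta>0$ with the following property. Let $X\subset G$ be a variety of dimension $n$ with $\beta(X)\leq\beta$, and let $s^0\in V^*$ satisfy $|s^0|\leq1$ on $X$. Then there is $s\in V^*$ such that $|s-s^0|\leq\delta$ and $|s|\geq\eta$ everywhere on $X$.
\end{theorem}

This is a uniform version of the classical fact that a globally generated bundle of rank greater than the dimension has a nowhere vanishing section. Applied to jet bundles, it yields Donaldson's holomorphic hypersurfaces and pencils with the hypothesis ``$k$ is large'' replaced by an $L^2$ interpolation property at single points (Theorem \ref{pencils} below). Here is one consequence, in which the bundle is the canonical bundle itself.

\begin{cor}\label{hyperbolic}
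For every $\lambda>0$ there are $r_0$ and $\eta>0$ such that every closed hyperbolic surface with first nonzero Laplace eigenvalue at least $\lambda$ and injectivity radius at least $r_0$ carries holomorphic 1-forms $\alpha$, $\alpha_0$, $\alpha_1$ satisfying, at every point,
\[
|\alpha|\leq1,\qquad |\alpha|+|\nabla\alpha|\geq\eta,\qquad \eta\leq|\alpha_0|^2+|\alpha_1|^2\leq1.
\]
\end{cor}

Thus the zeroes of $\alpha$ are simple and uniformly separated. Outside small discs around them, the flat metric $|\alpha|^2$ is comparable to the hyperbolic metric, with constants independent of the genus.

The earlier proofs of estimated transversality known to us are those of Donaldson, Auroux \cite{au} and Mohsen \cite{mo}, Gromov's version for open manifolds \cite{gr}, and the recent one of Hedenmalm and Xie on a fixed Riemann surface \cite{hx}. They all add up rapidly decaying peak sections and use the triangle inequality. The bounded polynomials of Ryll and Wojtaszczyk \cite{rw} and the explicit polynomials on $S^2$ of \cite{bemo} depend on the symmetry of the sphere. In Theorem \ref{main} the peak sections are only square summable. The same is true in Corollary \ref{hyperbolic}, where already on the disc they decay like $e^{-r}$ against area growth $e^r$. We keep Donaldson's scheme of peak sections and colours, but we control the sums by choosing signs, and we replace his local lemma by one with no logarithmic loss. Signs from discrepancy theory have been used before to build bounded or flat polynomials on the circle (see \cite{sp}, \cite{bbmst}).

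Our proof uses compactness, so $\eta$ is not explicit. Some dependence on $\beta$ is necessary: we show that $\eta$ cannot exceed $C_n/\beta$. If the sum in (\ref{shell}) is normalized by its mean rather than its maximum, then $1/\beta$ is exactly the right order for balanced varieties.

The paper is arranged as follows. Section \ref{background} recalls Donaldson's scheme and the tools we need. Section \ref{local} contains the local lemma, and section \ref{global} the proofs of Theorems \ref{bundle} and \ref{main}. Section \ref{applications} treats the applications, section \ref{size} the size of $\eta$, and the last section lists what remains open.

\section{Background}\label{background}

\subsection{Peak sections and colours}

Donaldson covers the manifold by balls of radius $k^{-1/2}$ and divides them into $r$ colours. He then treats the colours in turn, adding a multiple of a peak section for each ball. The multiple comes from a quantitative Sard lemma: a perturbation of size $\delta$ achieves transversality $\delta/\log^p(1/\delta)$ on the ball. Later colours must not undo earlier ones, so $\delta$ shrinks at least geometrically, and in the end $\log(1/\delta)$ is at least of order $r$. Interference between balls of one colour must therefore be smaller than $r^{-p}$, which Gaussian decay easily provides.

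With square summability alone there are two difficulties. The sum of the peak sections of one colour need not be bounded. Moreover, even with perfect cancellation, the interference is of order $r^{-1/2}$, which is too large for a logarithmic loss. Lemma \ref{komlos} deals with the first difficulty and Lemma \ref{sard} with the second.

\subsection{Analytic sets}

Let $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\omega_0=dd^c|z|^2$. The volume of an analytic set $Y$ of pure dimension $n$ in Euclidean space will be $\int_Y\omega_0^n$, a fixed multiple of its Hausdorff measure. We use the following standard facts (see \cite{ch}, \cite{de}). The first holds with no dependence on the ambient dimension.
\begin{itemize}
\item (Lelong) Let $Y$ be closed in a ball $B(a,r)$. Then $t^{-2n}\vol(Y\cap B(a,t))$ is nondecreasing for $t\leq r$. If $a\in Y$ and $F$ is a holomorphic vector valued function on the ball, then
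\begin{equation}\label{mean}
r^{2n}|F(a)|^2\leq\int_{Y}|F|^2\,\omega_0^n.
\end{equation}
In particular $\vol(Y)\geq r^{2n}$.
\item (Remmert) If $Y$ is an analytic set of pure dimension $n$ in an open subset of Euclidean space, then a proper holomorphic map defined on $Y$ has finite fibers, and its image is analytic of pure dimension $n$.
\item (Bishop) A local Hausdorff limit of closed analytic subsets of a domain, of pure dimension $n$ and bounded volume, is either empty or analytic of pure dimension $n$.
\end{itemize}

\subsection{Choosing signs}

The next statement was conjectured by Koml\'os and proved in 2026 by Guo, Fang and Lu \cite{gfl}. No originality is claimed for the proof, which follows, as we recall it, that of Karingula and Lovett \cite{kl}. We include it so that nothing below rests on these recent preprints.

\begin{lemma}[Guo, Fang, Lu]\label{komlos}
If $v_1,\dots,v_m\in\R^d$ have Euclidean norm at most $1$, there are signs $\xi_j=\pm1$ such that every coordinate of $\sum\xi_jv_j$ is at most $30$ in absolute value.
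\end{lemma}
{\bf proof}: We prove the following by induction on $m$, for all $l\geq 0$ at once. Let $p$ be a continuous probability density on $\R^d\times\{0,1\}^l\subset\R^{d+l}$, with compact support $S$ and barycenter $b$, such that $\int|p(\cdot+6v_j)-p|\leq2/3$ for every $j$. Then $b+\sum\xi_jv_j$ lies in the convex hull of $S$ for some signs $\xi_j$.

This is clear for $m=0$. Otherwise put $v=v_m$ and define a probability density with one more binary variable by
\[
p'(x,0)=\tfrac12\max\{p(x+3v),p(x-3v)\},\quad p'(x,1)=\tfrac12\min\{p(x+3v),p(x-3v)\}.
\]
Sorting two pairs of numbers does not increase their $\ell^1$ distance, so $p'$ satisfies the hypothesis for $v_1,\dots,v_{m-1}$. Its barycenter is $(b,\theta)$, where
\[
\theta=\tfrac12\Big(1-\tfrac12\int|p(\cdot+6v)-p|\Big)\geq\tfrac13.
\]
By induction there is $z=b+\sum_{j<m}\xi_jv_j$ such that $(z,\theta)$ is a convex combination of points of the support of $p'$. The points $(x,1)$ have total weight $\theta$ in this combination, and for them both $x\pm3v$ lie in $S$. For the points $(x,0)$, at least one of $x\pm3v$ lies in $S$. Hence $z+tv$ is in the convex hull of $S$ whenever $|t-t_0|\leq3\theta$, for some $t_0$ with $|t_0|\leq3(1-\theta)\leq2$. This interval contains $1$ or $-1$, which completes the induction.

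Now take $l=0$ and $p=\psi^2$, where $\psi=\prod_a30^{-1/2}\cos(\pi x_a/60)$ on $[-30,30]^d$ and $\psi=0$ elsewhere. Then $b=0$, and for $|u|\leq6$,
\[
\int|p(\cdot+u)-p|\leq2\|\psi(\cdot+u)-\psi\|_{L^2}\leq2\|\partial_u\psi\|_{L^2}=\frac{\pi|u|}{30}<\frac23.
\]
\qed

\section{Estimated transversality in a ball}\label{local}

Fix integers $0\leq n<R$ and $q>n$, and a number $v>0$. Let $B\subset\C^q$ be the open ball of radius $1/2$ and $B'$ the closed ball of radius $1/4$, both centered at the origin. Let $\mathcal S$ be the family of nonempty closed analytic subsets of $B\times\C^R$, of pure dimension $n$ and volume at most $v$, on which the second coordinate has norm at most $3$. One should think of $\Sigma\in\mathcal S$ as the graph of a multivalued function. We write $\Sigma+w$ for its translate by $(0,w)$.

For $0\leq i\leq n$ and a nonempty bounded set $\Sigma\subset\C^q\times\C^R$, define
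\[
D_i(\Sigma)=\inf_Z\,\sup_{z\in Z}\,\dist\big((z,0),\Sigma\big),
\]
where $Z$ ranges over the irreducible closed analytic subsets of $B$ that meet $B'$ and have dimension at least $i$. So $D_i$ measures how far the function is from vanishing on a set of dimension $i$, and $D_0(\Sigma)=\dist(B'\times\{0\},\Sigma)$. Each $D_i$ is $1$-Lipschitz for the Hausdorff distance. The point of the next lemma is that lowering $i$ by one costs only a constant factor, however small the perturbation is.

\begin{lemma}\label{sard}
For $0\leq i\leq n$ and $\tau>0$ there is $c\in(0,1)$ with the following property. Let $\Sigma\in\mathcal S$ and, if $i<n$, assume that $D_{i+1}(\Sigma)\geq\tau$. Then for every $0<\delta\leq c$ there is $w\in\C^R$ with $|w|\leq\delta$ and
\[
D_i(\Sigma+w)\geq c\delta,\qquad D_i(\Sigma-w)\geq c\delta.
\]
\end{lemma}
{\bf proof}: Suppose that for each $c=1/\nu$ the statement fails for some $\Sigma_\nu$ and $\delta_\nu\leq1/\nu$. After passing to a subsequence, the closures of the $\Sigma_\nu$ converge to a compact set $\Sigma_*$. By Bishop's theorem, $Z_*=\{z\in B:(z,0)\in\Sigma_*\}$ is an analytic set of dimension at most $n$. If $i<n$, then $D_{i+1}(\Sigma_*)\geq\tau$. So in every case $Z_*$ has dimension at most $i$ at each point of $B'$.

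\begin{enumerate}
\item {\em Boxes.} Given $a\in B'$, choose unitary coordinates $(z',z'')\in\C^i\times\C^{q-i}$ centered at $a$, such that the subspace $z'=0$ meets $Z_*$ near $a$ at most in $a$. There are then small open balls $U'\subset\C^i$, $U''\subset\C^{q-i}$ and $W\subset\C^R$ around the origins, such that $U=U'\times U''$ is relatively compact in $B$ and the wall
\[
\bar U'\times\partial U''\times\bar W
\]
is disjoint from $\Sigma_*$. Finitely many boxes $U_1,\dots,U_L$ of this kind cover $B'$. For some $\gamma>0$ and all large $\nu$, the set $\Sigma_\nu$ is at distance at least $\gamma$ from all the walls.

It follows that the projection of $\Sigma_\nu\cap(U_l\times W_l)$ to $U_l'\times W_l$ is proper. Its image $\Gamma_l$ is empty or analytic of pure dimension $n$, and has volume at most $v$.

\item {\em Choice of $w$.} Write $\delta=\delta_\nu$ and $c=1/\nu$, with $\nu$ large. Constants $C$ in this step do not depend on $\nu$. By monotonicity, $\Gamma_l$ has volume at most $C\delta^{2n}$ in the ball $B(0,4\delta)$. A ball of radius $c\delta/2$ centered on $\Gamma_l$ contains at least $(c\delta/2)^{2n}$ of this volume. So $\Gamma_l\cap B(0,3\delta)$ is covered by $Cc^{-2n}$ balls of radius $c\delta$.

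Choose $u_1,\dots,u_L\in\C^i$ and $w\in\C^R$ independently and uniformly in the balls of radius $\delta$. The probability that $(u_l,w)$ is within $c\delta$ of $\Gamma_l$ is at most
\[
Cc^{-2n}c^{2(i+R)}\leq Cc^2,
\]
because $R>n$. The same holds for $(u_l,-w)$. Hence, for large $\nu$, we can choose the $u_l$ and $w$ so that
\begin{equation}\label{away}
\dist\big((u_l,\pm w),\Gamma_l\big)>c\delta\qquad\text{for all $l$ and both signs.}
\end{equation}

\item {\em Conclusion.} Suppose that $D_i(\Sigma_\nu-w)<c\delta$. Then there is an admissible $Z$ such that every point of $Z\times\{w\}$ is within $c\delta$ of $\Sigma_\nu$. This $Z$ meets some $U_l$. Since $w\in W_l$ and $c\delta<\gamma$, it does not meet $\bar U_l'\times\partial U_l''$. The projection $Z\cap U_l\to U_l'$ is therefore proper, and it is onto because $\dim Z\geq i$.

Take $z\in Z\cap U_l$ with $z'=u_l$, and a point of $\Sigma_\nu$ within $c\delta$ of $(z,w)$. This point lies in $U_l\times W_l$, since $u_l$ and $w$ are small and the point is at distance at least $\gamma$ from the wall. Its projection belongs to $\Gamma_l$ and is within $c\delta$ of $(u_l,w)$, contrary to (\ref{away}). The same argument applies to $-w$.
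\end{enumerate}
Thus the statement does hold for $\Sigma_\nu$ and $\delta_\nu$, a contradiction.\qed

\section{Estimated transversality on a projective variety}\label{global}

Throughout this section $X\subset G$ has dimension $n<R$ and $\beta(X)\leq\beta$. All constants depend only on $n$, $R$ and $\beta$, unless we say otherwise. In particular they do not depend on $\dim V$.

\subsection{Charts and peak sections}

For $y\in G$ we use the chart which assigns to $T\in\operatorname{Hom}(y,y^\perp)$ its graph $x$, and we give $T$ the Hilbert-Schmidt norm. If $\theta_1,\dots,\theta_R$ are the principal angles between $x$ and $y$, then
\[
|T|^2=\sum\tan^2\theta_a,\qquad K(x,y)=\sum\cos^2\theta_a.
\]
The distance $\dist(x,y)=\|P_x-P_y\|_{HS}/\sqrt2$ has square $\sum\sin^2\theta_a$. So $\dist(x,y)\leq|T|$, and $\dist(x,y)<1/5$ implies that $x$ is in the chart with $|T|<1/4$.

For $t\leq1$ let $X_y(t)$ be the part of $X$ where $|T|<t$. A section $s\in V^*$ is represented in the chart by the holomorphic function
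\[
F_ys(T)=s\circ(1+T)\in y^*\cong\C^R.
\]
We have $\omega=dd^c\log\det(1+T^*T)$. This gives, for $|T|<1$,
\begin{equation}\label{compare}
\tfrac14\omega_0\leq\omega\leq\omega_0,\qquad |s|\leq|F_ys|\leq\sqrt2\,|s|,\qquad K(x,y)\geq\tfrac12.
\end{equation}
For $y\in X$, the last inequality and the definition of $\beta$ yield
\begin{equation}\label{volume}
\int_{X_y(1)}\omega^n\leq2\beta,\qquad \int_{X_y(1)}\omega_0^n\leq2\cdot4^n\beta.
\end{equation}

For $w\in y^*$ the {\em peak section} at $y$ is $\sigma_{y,w}=w\circ P_y$. It satisfies
\begin{equation}\label{peak}
F_y\sigma_{y,w}\equiv w,\qquad|\sigma_{y,w}|^2(x)\leq|w|^2K(x,y),\qquad\sum_{a=1}^R|\sigma_{y,e_a}|^2(x)=K(x,y),
\end{equation}
where $e_1,\dots,e_R$ is an orthonormal basis of $y^*$. Finally, set
\[
[s]_y=\sup_{X_y(0.8)}|F_ys|.
\]

The first lemma brings us to the setting of section \ref{local}, although the charts have unbounded dimension.

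\begin{lemma}\label{graphs}
There are constants $q$ and $v$ and, for $y\in X$ and $s\in V^*$, sets $\Sigma_y(s)\subset B\times\C^R$ such that:
\begin{enumerate}
\item $\Sigma_y(s)\in\mathcal S$ whenever $|s|\leq2$ on $X$,
\item the Hausdorff distance between $\Sigma_y(s)$ and $\Sigma_y(s')$ is at most $[s-s']_y$,
\item $\Sigma_y(s+\sigma_{y,w})=\Sigma_y(s)+w$,
\item $\sqrt2\,|s|\geq D_0(\Sigma_y(s))$ on $X_y(1/4)$.
\end{enumerate}
\end{lemma}
{\bf proof}: Choose a maximal $0.1$-separated subset of $X_y(0.7)$ for the norm of the chart. By (\ref{mean}) and (\ref{volume}) it has at most $q$ elements, for a constant $q>n$. Let $\pi$ be the orthogonal projection onto their linear span, which we identify with a subspace of $\C^q$. Then $|T-\pi T|\leq0.1$ on $X_y(0.7)$. Put
\[
Y=\{T\in X_y(0.7):|\pi T|<1/2\},\qquad\Sigma_y(s)=(\pi,F_ys)(Y).
\]
Since $|T|<0.6$ on $Y$, the map $\pi:Y\to B$ is proper. So $\Sigma_y(s)$ is a closed analytic set of pure dimension $n$, and it is nonempty because $0\in Y$. Statements 2, 3 and 4 follow at once from the definition, (\ref{compare}) and (\ref{peak}).

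If $|s|\leq2$ on $X$, then $|F_ys|\leq3$ on $X_y(1)$. The function $u=|T|^2+|F_ys|^2$ is smooth and plurisubharmonic on the chart, lies between $0$ and $10$ on $X_y(1)$, and satisfies $\vol\Sigma_y(s)\leq\int_{X_y(0.7)}(dd^cu)^n$. We bound this integral by the Chern-Levine-Nirenberg argument. Let $\chi$ be a cutoff function of $|T|^2$, equal to $1$ for $|T|\leq t$ and supported in $|T|<t'\leq1$. Then $dd^c\chi\leq C\omega_0$, with $C$ depending only on $t$ and $t'$. Stokes' theorem on $X$ gives, for $0\leq l<n$,
\[
\int_{X_y(t)}(dd^cu)^{l+1}\wedge\omega_0^{n-l-1}\leq10\,C\int_{X_y(t')}(dd^cu)^{l}\wedge\omega_0^{n-l}.
\]
Applying this $n$ times, with radii increasing from $0.7$ to $1$, and using (\ref{volume}), we obtain the constant $v$.\qed

To apply Lemma \ref{komlos} we must express sup norms in terms of coordinates. We use Bergman's doubly orthogonal bases.

\begin{lemma}\label{coordinates}
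For each $y\in X$ there is a linear map $A_y$ from $V^*$ to some $\C^{N_y}$ such that
\[
\|A_ys\|_{\ell^2}^2=\int_{X_y(1)}|s|^2\omega^n,\qquad[s]_y\leq C\|A_ys\|_{\ell^\infty}.
\]
\end{lemma}
{\bf proof}: Consider $V^*$ modulo the sections that vanish on $X_y(1)$. Choose a basis $(f_l)$ which is orthonormal in $L^2(X_y(1),\omega^n)$ and orthogonal in $L^2(X_y(0.9),\omega^n)$, and let $A_ys$ be the coordinates of $s$ in it. By (\ref{mean}) and (\ref{compare}), for $T\in X_y(0.9)$ each of the $R$ components of $s\mapsto F_ys(T)$ is a functional of norm at most $C$ for the first inner product. Hence $\sum_l|f_l|^2\leq C$ on $X_y(0.9)$. By orthogonality and (\ref{volume}),
\[
\int_{X_y(0.9)}|s|^2\omega^n\leq\|A_ys\|^2_{\ell^\infty}\sum_l\int_{X_y(0.9)}|f_l|^2\omega^n\leq C\|A_ys\|^2_{\ell^\infty}.
\]
A second application of (\ref{mean}) bounds $[s]_y^2$ by a constant times the left hand side.\qed

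\subsection{Colours and signs}

Fix a maximal $1/5$-separated subset $\{y_j\}$ of $X$ for the distance $\dist$. From now on we write the index $j$ in place of $y_j$. The sets $X_j(1/4)$ cover $X$, and the sets $X_j(1/10)$ are disjoint.

\begin{lemma}\label{colours}
There is a constant $C_0\geq1$ such that, for every $r\geq1$, the indices can be divided into $r$ colours with the following property. Let $I$ be a colour, and let $\sigma_j=\sigma_{j,w_j}$ with $|w_j|\leq\delta$ for $j\in I$. Then there are signs $\xi_j$ such that
\[
\Big[\sum_{j\in I}\xi_j\sigma_j\Big]_i\leq C_0\delta\quad\text{for all }i,\qquad
\Big[\sum_{j\in I,\,j\neq i}\xi_j\sigma_j\Big]_i\leq\frac{C_0\delta}{\sqrt r}\quad\text{for all }i\in I.
\]
\end{lemma}
{\bf proof}: By (\ref{mean}) and (\ref{compare}), every section satisfies $|s|^2(y_j)\leq C\int_{X_j(1/10)}|s|^2\omega^n$. Sum this over $j$, and over the sections $\sigma_{x,e_a}$ of (\ref{peak}). We get
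\[
\sum_jK(x,y_j)\leq C\int_XK(x,\cdot)\,\omega^n\leq C\beta\qquad\text{for all }x\in X.
\]
In particular, by (\ref{compare}), each point of $X$ lies in a bounded number of the sets $X_j(1)$. It follows that the numbers
\[
Q_{ij}=\int_{X_i(1)}K(x,y_j)\,\omega^n(x)
\]
have bounded sums over $i$ for each $j$. By (\ref{volume}) they also have bounded sums over $j$ for each $i$. Let $C_1$ bound both.

We now use a standard paving argument (see \cite{bhkw}). Choose the colouring that minimizes the sum of $Q_{ij}+Q_{ji}$ over pairs of distinct indices of the same colour. Changing the colour of a single index $j$ cannot lower this sum. So, if $I$ is the colour of $j$,
\[
\sum_{i\in I,\,i\neq j}Q_{ij}\leq\frac1r\sum_{i\neq j}(Q_{ij}+Q_{ji})\leq\frac{2C_1}r.
\]

For $j\in I$ form a vector $v_j$ made of two lists of blocks. The first list is $(A_i\sigma_j)$, where $i$ runs over all indices. The second is $(\sqrt r\,A_i\sigma_j)$, where $i$ runs over $I$, with the block $i=j$ replaced by zero. By (\ref{peak}) we have $\|A_i\sigma_j\|_{\ell^2}^2\leq\delta^2Q_{ij}$, so $|v_j|^2\leq3C_1\delta^2$. Lemma \ref{komlos}, applied to real and imaginary parts, gives signs for which every coordinate of $\sum\xi_jv_j$ has modulus at most $C\delta$. By Lemma \ref{coordinates}, the two lists give the two inequalities.\qed

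\subsection{Lowering the dimension of the zero set}

{\bf proof of Theorem \ref{bundle}}: We show, for $i=n,n-1,\dots,0$, that there are $\tau_i>0$, depending only on $n$, $R$, $\beta$ and $\delta$, and a section $s$ such that
\begin{equation}\label{induction}
\sup_X|s-s^0|\leq\frac{n+1-i}{n+1}\,\delta,\qquad D_i(\Sigma_j(s))\geq2\tau_i\quad\text{for all }j.
\end{equation}
For $i=0$ this is the theorem, by statement 4 of Lemma \ref{graphs}.

Start with the section obtained for $i+1$. If $i=n$, start with $s^0$ and put $\tau_{n+1}=1$. Let $c$ be given by Lemma \ref{sard} for $\tau=\tau_{i+1}$. Choose an integer $r\geq(4C_0/c)^2$, take the colours $I_1,\dots,I_r$ of Lemma \ref{colours}, and set
\[
\delta_1=\min\Big\{c,\ \frac{\tau_{i+1}}{2C_0},\ \frac{\delta}{2C_0(n+1)}\Big\},\qquad\delta_{t+1}=\frac{c}{8C_0}\,\delta_t.
\]
We modify the section in $r$ steps, and step $t$ will change it by at most $C_0\delta_t$ in every seminorm $[\,\cdot\,]_j$. The total change is then at most $2C_0\delta_1$, which gives the first inequality in (\ref{induction}). It also ensures that every intermediate section $s$ has $|s|\leq2$ on $X$ and, if $i<n$, has $D_{i+1}(\Sigma_j(s))\geq\tau_{i+1}$ for all $j$. So Lemma \ref{sard} is available at every step.

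Let $s$ be the section before step $t$. For each $j\in I_t$, Lemma \ref{sard} gives $w_j$ with $|w_j|\leq\delta_t$ such that $\sigma_j=\sigma_{j,w_j}$ satisfies
\[
D_i\big(\Sigma_j(s\pm\sigma_j)\big)\geq c\delta_t\qquad\text{for both signs.}
\]
Take the signs of Lemma \ref{colours} and replace $s$ by $s+\sum_{j\in I_t}\xi_j\sigma_j$. This changes $s$ by at most $C_0\delta_t$, as required.

Fix $j\in I_t$. The other terms added in step $t$ move $\Sigma_j$ by at most $C_0\delta_t/\sqrt r\leq c\delta_t/4$. All the later steps together move it by at most $2C_0\delta_{t+1}=c\delta_t/4$. At the end, therefore,
\[
D_i(\Sigma_j(s))\geq c\delta_t/2\geq c\delta_r/2.
\]
This proves (\ref{induction}) with $\tau_i=c\delta_r/4$.\qed

{\bf proof of Theorem \ref{main}}: Embed $X$ in the Grassmannian of $(n+1)$-planes in $\C^{N+1}\otimes\C^{n+1}$ by $x\mapsto x\otimes\C^{n+1}$. This multiplies both $\omega$ and $K$ by $n+1$, so it multiplies $\beta(X)$ by $(n+1)^{n+1}$. A section is now a list of linear forms $(s_0,\dots,s_n)$, and its squared norm is $\sum|s_a|^2$. Apply Theorem \ref{bundle} with $R=n+1$, $s^0=0$ and $\delta=1$.\qed

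\section{Balanced varieties, pencils and hyperbolic surfaces}\label{applications}

\subsection{Balanced varieties and polynomials}

{\bf proof of Corollary \ref{balanced}}: If $X$ is balanced, taking traces gives $\int_Xxx^*\omega^n=\frac d{N+1}\,\mathrm{Id}$, so
\[
\beta(X)=\frac d{N+1}.
\]
A smooth curve of genus $g\geq1$, embedded by a complete linear system of degree $d>2g$, is Chow stable \cite{mu}. It can therefore be balanced by a projective transformation \cite{zh}. In that position $\beta=d/(d-g+1)<2$. This proves the first statement.

For the second, apply Theorem \ref{main} to the image $X_k$ of $X$ under $z\mapsto z^{\otimes k}$. Fix $y\in X$, and let $m(t)$ be the $\omega^n$-volume of the part of $X$ where $1-|\langle x,y\rangle|^2<t$. In the affine chart centered at $y$ this part is $X\cap B(0,a)$, with $t=a^2/(1+a^2)$. Stokes' theorem gives
\[
m(t)=(1+a^2)^{-n}\int_{X\cap B(0,a)}\omega_0^n.
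\]
So $m(t)/t^n$ is nondecreasing by Lelong's theorem, and hence $m(t)\leq d\,t^n$. It follows that
\[
\int_X|\langle x,y\rangle|^{2k}(k\omega)^n=k^n\int_0^1k(1-t)^{k-1}m(t)\,dt\leq d\,k^n\binom{n+k}{n}^{-1}\leq n!\,d.
\]
Thus $\beta(X_k)\leq n!\,d$ for every $k$.\qed

\subsection{Hypersurfaces and pencils}

On a manifold of bounded geometry, $\beta$ is controlled by interpolation at single points.

\begin{prop}\label{generated}
Let $M$ be a compact connected complex manifold of dimension $m$ with a Hermitian form $\omega_M$, and $E$ a Hermitian holomorphic bundle of rank $R>m$. Let $H$ be a space of holomorphic sections of $E$, with a Hilbert norm $\|\cdot\|$. Suppose that:
\begin{enumerate}
\item each point is the center of a holomorphic chart onto the unit ball, with a holomorphic frame of $E$, in which both metrics are within a factor $\Lambda$ of the standard ones,
\item $\int_M|s|^2\omega_M^m\leq\Lambda\|s\|^2$ for all $s\in H$,
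\item each vector $e\in E_p$, at each point $p$, is the value of some $s\in H$ with $\|s\|\leq\Lambda|e|$.
\end{enumerate}
Then, given $s^0\in H$ with $|s^0|\leq1$ and $0<\delta\leq1$, there is $s\in H$ with $|s-s^0|\leq\delta$ and $|s|\geq\eta$ on $M$, where $\eta>0$ depends only on $m$, $R$, $\Lambda$ and $\delta$.
\end{prop}
{\bf proof}: Let $V=H^*$, and let $\phi(p)\subset V$ be the image of the transpose of evaluation at $p$. This defines a holomorphic map $\phi:M\to G$. The number $|s|(\phi(p))$ is the least norm of an element of $H$ with the same value as $s$ at $p$. By 3, and by 1, 2 and the mean value inequality, it is comparable to $|s(p)|$. In view of Theorem \ref{bundle}, it suffices to bound $\beta(X)$ for the irreducible variety $X=\phi(M)$, whose dimension $n$ is at most $m$.

In the chart at $p$, the transpose of evaluation is a holomorphic family of maps $\C^R\to V$. It is bounded on the ball of radius $1/2$ and bounded below at the origin. Cauchy's inequality then gives $\phi^*\omega\leq C\omega_M$ at $p$, and hence on all of $M$. A generic fiber of $\phi$ has pure dimension $m-n$, so its volume is at least $1/C$ by Lelong's inequality in a chart. Integrating over the fibers, we find for all $s\in H$ that
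\[
\int_X|s|^2\omega^n\leq C\int_M|s|^2\,\phi^*\omega^n\wedge\omega_M^{m-n}\leq C\|s\|^2.
\]
By (\ref{peak}), $K(\cdot,y)$ is a sum of $R$ functions $|s|^2$ with $\|s\|=1$. Hence $\beta(X)\leq CR$.\qed

\begin{definition}
Let $X$ be a compact connected Hermitian manifold and $L$ a Hermitian holomorphic line bundle on it. We say that $L$ {\em generates $l$-jets with bound $\Lambda$} if each point is the center of a holomorphic chart onto the unit ball, with a holomorphic frame of $L$, such that:
\begin{itemize}
\item the two metrics and their inverses have $\mathcal C^2$ norm at most $\Lambda$,
\item each monomial of degree at most $l$ is the $l$-jet at the origin of a global holomorphic section of $L^2$ norm at most $\Lambda$.
\end{itemize}
\end{definition}

For a fixed positive bundle over a fixed K\"ahler manifold, the usual peak sections show that $L^k$ has this property for large $k$, with a bound independent of $k$, when the metric is multiplied by $k$. The next theorem says that this is all one needs. We write $\nabla$ for the $(1,0)$ part of the Chern connections.

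\begin{theorem}\label{pencils}
For every $n\geq1$ and $\Lambda$ there is $\eta>0$ such that the following holds whenever $X$ has dimension $n$ and $L$ generates $l$-jets with bound $\Lambda$.
\begin{enumerate}
\item If $l\geq0$, there are holomorphic sections $s_0,\dots,s_n$ satisfying (\ref{shell}).
\item If $l\geq1$, there is a holomorphic section with $|s|\leq1$ and $|s|+|\nabla s|\geq\eta$.
\item If $l\geq2$, there are holomorphic sections with $|s_0|^2+|s_1|^2\leq1$ such that, for every unit vector $\mu\in\C^2$ and every unit vector $v\in T^{1,0}X$, the section $t=\mu_0s_0+\mu_1s_1$ satisfies
\[
|s_0|+|s_1|+|\nabla t|\geq\eta,\qquad|t|+|\nabla t|+|\nabla_v\nabla t|\geq\eta.
\]
\end{enumerate}
\end{theorem}

The first inequality in 3 says that the pair $(s_0,s_1)$ is uniformly transverse to zero. The second says that the singular points of all members of the pencil are uniformly nondegenerate.

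\medskip
{\bf proof}: For 1 and 2, apply Proposition \ref{generated} to $L^{\oplus(n+1)}$ and to the jet bundle $J^1L$. Both have rank $n+1$, and we use the $L^2$ norm on sections of $L$. For 3, let $H$ be the space of pairs of sections and consider two bundles.
\begin{itemize}
\item Over $X\times\CP^1$, let $E_1$ be the bundle of 1-jets of pairs, modulo those with $s_0=s_1=0$ and $\nabla t=0$. Its rank is $n+2$ and its base has dimension $n+1$. Give it the squared norm $|s_0|^2+|s_1|^2+|\nabla t|^2$.
\item Over $\mathbb P(TX)\times\CP^1$, let $E_2$ be the bundle of 2-jets of pairs, modulo those with $t=0$, $\nabla t=0$ and $\nabla_v\nabla t=0$. Its rank is $2n+1$ and its base has dimension $2n$. Give it the squared norm $|t|^2+|\nabla t|^2+|\nabla_v\nabla t|^2$.
\end{itemize}
The defining equations do not depend on the connections, so these are holomorphic bundles. Over a chart, each of the four bundles is the product of the ball with a fixed bundle over a fixed compact manifold. Covariant and ordinary jets differ there by a bounded triangular transformation, so the metrics are comparable to product metrics. This gives hypothesis 1 of the proposition, with a bound depending on $n$ and $\Lambda$. Hypothesis 2 follows by integrating Cauchy's inequalities on small balls, and hypothesis 3 is the generation of jets.

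By Cauchy's inequalities again, the sup norms of a pair as a section of $E_1$ and of $E_2$ are both comparable to $\sup_X(|s_0|+|s_1|)$. Apply the proposition to $E_1$ with $s^0=0$, which gives the first inequality in 3. Then apply it to $E_2$, starting from a fixed multiple of the pair just obtained, with $\delta$ so small that the first inequality survives with half the constant. Dividing by a constant gives the normalization.\qed

\subsection{Hyperbolic surfaces}

{\bf proof of Corollary \ref{hyperbolic}}: By Theorem \ref{pencils}, it is enough to show that the canonical bundle generates 1-jets with a fixed bound once $r_0$ is large. Identify the ball of radius $r_0$ about a point with a ball about $0$ in the Poincar\'e disc. As chart we use a fixed smaller disc, rescaled. Let $\chi$ be a cutoff function equal to $1$ on the ball of radius $r_0-2$ and supported in that of radius $r_0-1$, with $|d\chi|\leq2$.

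The forms $\gamma=dz$ and $\gamma=z\,dz$ are square integrable on the Poincar\'e disc. Hence $\|d(\chi\gamma)\|_{L^2}$ tends to zero as $r_0$ tends to infinity. On the surface we have the orthogonal decomposition
\[
\chi\gamma=\gamma'+\partial u,
\]
where $\gamma'$ is holomorphic and $u$ is a function. Then $\bar\partial\partial u=d(\chi\gamma)$, so
\[
\|\partial u\|_{L^2}\leq C\lambda^{-1/2}\|d(\chi\gamma)\|_{L^2}.
\]
The form $\partial u$ is holomorphic where $\chi=1$, so its 1-jet at the origin is small when $r_0$ is large in terms of $\lambda$. The two forms $\gamma'$ thus have bounded $L^2$ norms, and their 1-jets are close to those of $dz$ and $z\,dz$. Suitable linear combinations have exactly the required jets.\qed

\section{Upper and lower bounds for $\eta$}\label{size}

Given linear forms $s_0,\dots,s_n$, write $\rho=\sum|s_a|^2$, and let $\bar\rho$ be the mean of $\rho$ over $X$ with respect to $\omega^n$. With $\bar\rho$ in place of $\max\rho$, Donaldson's question can be answered up to a factor depending on $n$. We use the polynomial form of the complex plank theorem.

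\begin{theorem}[Ortega-Moreno; see {\cite[Theorem 1.2]{gkp}}]\label{plank}
Let $P$ be a nonzero complex homogeneous polynomial of degree $D$. A point where $|P|$ attains its maximum on the unit sphere is at angular distance at least $\arcsin(1/\sqrt D)$ from the zero set of $P$.
\end{theorem}

\begin{prop}\label{order}
On every balanced variety $X$ of dimension $n$ there are linear forms $s_0,\dots,s_n$, not all zero, with
\[
\min_X\rho\geq\frac{\bar\rho}{(n+1)\,\beta(X)}.
\]
Conversely, for each $n$ there are balanced varieties with $\beta(X)$ arbitrarily large, on which every choice of forms has $\min_X\rho\leq C_n\,\bar\rho/\beta(X)$. In particular, the best constant in Theorem \ref{main} is $O(1/\beta)$ along a sequence of values of $\beta$ tending to infinity.
\end{prop}
{\bf proof}: View $(s_0,\dots,s_n)$ as a matrix $S$, with the Hilbert-Schmidt norm. Since $X$ is balanced, $\bar\rho=|S|^2/(N+1)$. The Chow form of $X$ is a homogeneous polynomial in $S$ of degree $(n+1)d$, which vanishes exactly when $S$ kills a point of $X$. Let $S$ maximize its modulus on the unit sphere. For a unit vector $x$ over $X$, the distance from $S$ to the linear space of matrices that kill $x$ is $|Sx|$. Theorem \ref{plank} therefore gives $|Sx|^2\geq1/((n+1)d)$. As $\beta(X)=d/(N+1)$, this is the first statement.

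For the converse, choose $O(\epsilon^{-2})$ hyperplanes of the form $az_0+bz_1=0$ in $\C^{n+2}$, such that every unit vector is within $\epsilon$ of one of them. Let $X\subset\CP^{n+1}$ be the union of their images under a fixed finite unitary group that acts irreducibly. By Schur's lemma $X$ is balanced. We have $\beta(X)\leq C_n\epsilon^{-2}$, and $\beta(X)$ tends to infinity as $\epsilon$ tends to zero. Any $S$ kills some unit vector, and that vector is within $2\epsilon$ of a unit vector $x$ over $X$. So $\rho(x)\leq4\epsilon^2|S|^2=4(n+2)\epsilon^2\bar\rho$.\qed

For example, the Veronese embeddings of $\CP^n$ are balanced with $\beta\leq n!$. So in every degree there are $n+1$ polynomials with $\min\rho\geq\bar\rho/(n+1)!$. On $S^2$ this reads $\min\rho\geq\bar\rho/2$.

\section{Further remarks}

We have not determined the best constant in (\ref{shell}) for any particular manifold, including $S^2$, and we make no new claim about non-integrable almost complex structures.

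The constant in Theorem \ref{main} is ineffective only because of the compactness argument in Lemma \ref{sard}. An effective version of that lemma would still give a poor bound, since each colour costs a constant factor and there are $n+1$ rounds of colours. The forms of Proposition \ref{order} are far better from below, but we do not know how to bound them from above. This suggests the following:
\begin{conj}
For each $n$, the constant in Theorem \ref{main} can be taken to be a negative power of $\beta$ times a constant.
\end{conj}
This seems to be open even for $n=0$. In that case it asks for a linear form that is neither large nor small on any member of a finite set of unit vectors, and so for a common extension of the plank theorem and of Lemma \ref{komlos}.

\end{document}
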